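\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\soc}{{\rm soc}}
\newcommand{\Dsg}{\mathbf{D}_{\rm sg}}
\newcommand{\Kac}[1]{\mathbf{K}_{\rm ac}(#1\mbox{-{\rm Inj}})}
\newcommand{\per}{\mathbf{per}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ph}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tU}{\widetilde{U}}

\begin{document}
\title[Compact-completions]{Non-uniqueness and non-existence of compact-completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

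\begin{abstract}
We prove that a compactly generated triangulated category is not determined by its compact objects, and that a small triangulated category need not occur as the compact objects of any such category. Local rings with a central radical of square zero, a fixed residue field and a fixed embedding dimension at least two all have the same singularity category. We show that the homotopy category of acyclic complexes of injective modules determines such a ring up to isomorphism. This yields counterexamples to uniqueness among finite commutative rings, and among finite dimensional algebras over any imperfect field. Uniqueness also fails for derived categories of connective dg rings. Finally, we construct a countable triangulated category with no compact-completion.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a left noetherian ring. Its \emph{singularity category} $\Dsg(R)$ is obtained from the bounded derived category of finitely generated modules by annihilating the perfect complexes \cite{Buc, Orl}. By \cite{Kra05}, the homotopy category $\Kac{R}$ of acyclic complexes of injective modules is compactly generated, and its compact objects form the idempotent completion of $\Dsg(R)$. In the terminology of \cite{CLW}, it is a \emph{compact-completion} of the singularity category.

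Two basic questions arise for an arbitrary small triangulated category: does it have a compact-completion, and can it have more than one? Chen, Liu and Wang record the second question as open in \cite[Section~2]{CLW}; compare \cite[Section~2]{Kra05}. They prove that a singular equivalence given by a bimodule, projective on both sides, yields an equivalence between the homotopy categories of acyclic complexes of injective modules \cite[Proposition~3.1]{CLW}. For the homotopy category of finite spectra, uniqueness is the subject of a conjecture of Margolis \cite{Mar}.

There is a good deal of positive evidence. A dg enhancement always provides a compact-completion \cite{Kel}. Two rings with equivalent perfect derived categories have equivalent unbounded derived categories \cite{Ric}. The conjecture of Margolis holds for those completions that come from model categories \cite{Schw}. If the compact objects form a countable category, then they determine the completion modulo phantom morphisms \cite{Nee97, CS}. Certain intermediate categories can be constructed from the compact objects alone \cite{Kra20, Nee18b}; see \cite{CNS} for recent work in the presence of enhancements.

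We show that both existence and uniqueness fail. The simplest counterexample to uniqueness consists of the two commutative rings
$$\F_p[x,y]/(x,y)^2 \quad \mbox{and}\quad \Z[y]/(p,y)^2.$$
Their singularity categories are triangle equivalent, but their homotopy categories of acyclic complexes of injective modules are not equivalent, even as ordinary categories. This is a special case of Theorem~\ref{thm:main}. In the class of local rings considered there, the singularity category depends only on the residue field and the embedding dimension, whereas its compact-completion remembers the whole ring. We obtain counterexamples among finite dimensional algebras over any imperfect field and, over any field, a singularity category with infinitely many inequivalent compact-completions.

One might hope that uniqueness is restored if there is a compact generator without positive self-extensions. Theorem~\ref{thm:dg} shows that it is not: Rickard's result already fails for dg rings concentrated in degrees $-1$ and $0$. Finally, Theorem~\ref{thm:none} gives a countable triangulated category that has no compact-completion at all. To our knowledge, no counterexample to either existence or uniqueness was known.

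Let us indicate the origin of the ingredients. Schlichting \cite{Sch} observed that $\F_p[x]/(x^2)$ and $\Z/p^2$ have equivalent stable categories with different enhancements; see also \cite{DS}. For this pair, the compact-completions are still equivalent. Hochschild classes of field extensions are used to produce different enhancements in \cite{RV}; see also \cite{RSV}. Our description of the singularity category is that of \cite{Chen11}. The complexes in Section~\ref{sec:acyclic} correspond to graded modules over Leavitt algebras \cite{CY}, and our use of infinite words is modelled on \cite{Chen15}. The example in Theorem~\ref{thm:none} is assembled from the triangulated category without models of Muro, Schwede and Strickland \cite{MSS}, which itself causes no such difficulty with phantom morphisms. The new point, common to all three theorems, is that phantom morphisms make part of the information in an enhancement visible in the triangulated category, and even in its additive structure.

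The paper is organized as follows. Section~2 collects the required background. In Section~3, we compute the singularity categories of our local rings. In Section~4, we describe their acyclic complexes of injective modules, and construct one on which the radical acts faithfully. In Section~5, we recover the ring and give examples. Sections~6 and~7, which are independent of Sections~3--5, treat connective dg rings and non-existence, respectively.

In Sections~2--5, we fix a commutative ring $k$, and algebras, categories and functors are $k$-linear. The choice $k=\Z$ imposes no condition on equivalences, since any equivalence between additive categories is additive. In Sections~6 and~7, we take $k=\Z$. Modules are left modules.

\section{Compact-completions and phantom morphisms}

In this section, we fix terminology and state the known results that will be used.

Let $\T$ be a triangulated category with coproducts and with translation functor $\Sigma$. We write $\T^c$ for the full subcategory of those objects $C$ for which $\Hom_\T(C,-)$ preserves coproducts; these objects are \emph{compact}. For a small triangulated category $\mathcal{C}$, we write $\mathcal{C}^\natural$ for its idempotent completion, which is again triangulated \cite{BS}. A \emph{compact-completion} of $\mathcal{C}$ is a compactly generated triangulated category $\T$ together with a triangle equivalence $\mathcal{C}^\natural\simeq \T^c$.

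A morphism $f$ in $\T$ is \emph{phantom} if $\Hom_\T(C,f)=0$ for every compact object $C$. The phantom morphisms form an ideal $\Ph$, and we set $\overline{\T}=\T/\Ph$. A phantom morphism with compact source is zero, so $\T^c$ is a full subcategory of $\overline{\T}$. We denote by $Z(\mathcal{A})$ the \emph{center} of a category $\mathcal{A}$, that is, the algebra of natural endomorphisms of its identity functor.

\begin{lem}\label{lem:center}
Let $\T$ and $\T'$ be triangulated categories with coproducts.
\begin{enumerate}
\item The restriction map $Z(\overline{\T})\rightarrow Z(\T^c)$ is injective.
\item Any equivalence $\T\rightarrow \T'$ of the underlying $k$-linear categories induces an equivalence $\overline{\T}\rightarrow \overline{\T'}$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $z\in Z(\overline{\T})$ vanishes on $\T^c$. For any $f\colon C\rightarrow X$ with $C$ compact, we have $z_Xf=fz_C=0$. Hence $z_X$ is represented by a phantom morphism, which proves (1). For (2), an equivalence preserves coproducts, hence compact objects, hence phantom morphisms.
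\end{proof}

Let $R$ be a left noetherian algebra. We write $R\mbox{-mod}$ for the category of finitely generated modules, $R\mbox{-\underline{mod}}$ for its stable category modulo projectives, and $\Omega$ for the syzygy functor. By \cite{KV} and \cite[Theorem~3.8]{Bel}, the pair $(\Dsg(R),\Sigma)$ is the \emph{stabilization} of $(R\mbox{-\underline{mod}},\Omega)$. This means that every object is isomorphic to some $\Sigma^iM$ with $M\in R\mbox{-mod}$, that $\Omega M\simeq\Sigma^{-1}M$ naturally, and that
\begin{align}\label{equ:stab}
\Hom_{\Dsg(R)}(\Sigma^iM,\Sigma^jN)=\varinjlim_l\; \underline{\Hom}_R(\Omega^{l-i}M,\Omega^{l-j}N).
\end{align}

We call a complex of injective modules \emph{minimal} if in each degree the cocycles form an essential submodule. The following results are due to Krause \cite[Lemma~2.1, Proposition~2.3, Corollary~5.4 and Appendix~B]{Kra05}; compare \cite[Theorem~2.2]{CLW}.

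\begin{thm}\label{thm:Krause}
The category $\Kac{R}$ is compactly generated, and each of its objects is isomorphic to a minimal complex. There is a triangle functor $S\colon \Dsg(R)\rightarrow \Kac{R}$ which makes it a compact-completion of $\Dsg(R)$. For $M\in R\mbox{-{\rm mod}}$ and $X\in\Kac{R}$, there are isomorphisms
\begin{align}\label{equ:rep}
\Hom(S(M),\Sigma^jX)\simeq H^j\Hom_R(M,X),
\end{align}
natural in $M$ and $X$. \hfill $\square$
\end{thm}

\section{Local rings with radical square zero}

In this section, we introduce a class of algebras and show that they share one singularity category. Fix a $k$-algebra $K$ which is a field, and an integer $n\geq 1$.

\begin{defn}
A $k$-algebra $R$ is \emph{of type $(K,n)$} if it is local with residue field $K$, and its radical $\m$ is central and satisfies $\m^2=0$ and $\dim_K\m=n$.
\end{defn}

Such an algebra is artinian on both sides, but need not be commutative. The basic example is $K[x_1,\dots,x_n]/(x_1,\dots,x_n)^2$. In general, the projection $R\rightarrow K$ need not have a multiplicative section. We identify semisimple $R$-modules with $K$-vector spaces.

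For artin algebras, the next result is contained in \cite{Chen11}. We include the argument, since our rings need not be finite over their centers.

\begin{prop}\label{prop:sing}
Let $R$ be of type $(K,n)$.
\begin{enumerate}
\item Up to triangle equivalence, $\Dsg(R)$ depends only on $(K,n)$. It is idempotent-complete.
\item Every object of $\Dsg(R)$ is a direct summand of a finite direct sum of copies of $K$. The center of $\Dsg(R)$ is $K$, where $\lambda\in K$ acts on the module $K$ by multiplication.
\end{enumerate}
\end{prop}

\begin{proof}
The socle of a projective module $P$ is $\m P$, and any morphism from $P$ to a semisimple module vanishes on $\m P$. Therefore, no nonzero morphism between semisimple modules factors through a projective one, and the functor $K\mbox{-mod}\rightarrow R\mbox{-\underline{mod}}$ is fully faithful. Its essential image contains all syzygies, as $\m^2=0$. Since $\m$ is central, there are natural isomorphisms
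$$\Omega V\simeq \m\otimes_KV\simeq V^{n}$$
for $V\in K\mbox{-mod}$. By (\ref{equ:stab}), the pair $(\Dsg(R),\Sigma)$ is the stabilization of $K\mbox{-mod}$ with respect to the functor $V\mapsto V^n$. This pair depends only on $(K,n)$.

Up to isomorphism, every morphism in $\Dsg(R)$ is a translate of a $K$-linear map, and every idempotent is a translate of an idempotent $K$-linear map. Hence idempotents split, and every morphism is the direct sum of an isomorphism and a zero morphism. It follows that the exact triangles are, up to isomorphism, the direct sums of rotations of trivial triangles. Thus the triangulation is determined by the pair $(\Dsg(R),\Sigma)$. This proves (1).

For $j\geq 0$, we have $\Sigma^{-j}K\simeq K^{n^j}$, and therefore $K\simeq (\Sigma^jK)^{n^j}$. This gives the first assertion of (2). Consequently, the center of $\Dsg(R)$ is the center of the endomorphism algebra of $K$. By (\ref{equ:stab}), this algebra is the union of a chain of unital embeddings of the matrix algebras $M_{n^j}(K)$. Its center consists of the scalars.
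\end{proof}

\section{An explicit acyclic complex}\label{sec:acyclic}

In this section, we study $\T=\Kac{R}$ for an algebra $R$ of type $(K,n)$. Let $E$ be the injective envelope of $K$, so that each injective module is a direct sum of copies of $E$. We set
$$\m^*=\Hom_K(\m,K)\quad \mbox{and}\quad R^\dagger=\End_R(E).$$

\begin{lem}\label{lem:inj}
The following statements hold.
\begin{enumerate}
\item For an injective module $I$, the assignment $x\mapsto (m\mapsto mx)$ induces a natural isomorphism
$$I/\soc\, I\stackrel{\sim}\longrightarrow \Hom_K(\m,\soc\, I)=\m^*\otimes_K\soc\, I.$$
\item The algebra $R^\dagger$ is of type $(K,n)$. Its radical consists of the multiplications by elements of $\m$, and the residue class of $\gamma\in R^\dagger$ is the scalar by which $\gamma$ acts on $\soc\, E$.
\item There is an isomorphism $(R^\dagger)^\dagger\simeq R$ of $k$-algebras.
\end{enumerate}
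\end{lem}

\begin{proof}
(1) The restriction map $I=\Hom_R(R,I)\rightarrow \Hom_R(\m,I)$ is surjective with kernel $\soc\, I$. The induced bijection is $K$-linear because $\m$ is central.

(2) By injectivity, restriction to the socle gives a surjection $R^\dagger\rightarrow K$. By (1), its kernel is
$$\Hom_K(E/\soc\, E,\soc\, E)=\Hom_K(\m^*,K)=\m,$$
where $m\in \m$ corresponds to the multiplication by $m$. This ideal has square zero and is central in $R^\dagger$.

(3) As an $R^\dagger$-module, $E$ has a simple socle and has length $n+1$. By (1) applied to $R^\dagger$, the injective envelope of the simple $R^\dagger$-module also has length $n+1$. So this envelope is $E$. By (2) applied to $R^\dagger$, the action map $R\rightarrow \End_{R^\dagger}(E)$ is bijective on radicals and on residue fields. Hence it is an isomorphism.
\end{proof}

Let $X$ be a minimal complex of injective modules, and set $V^j=\soc\, X^j$. The differential vanishes on $V^j$, and $X^j/V^j$ is semisimple. By Lemma~\ref{lem:inj}(1), the differential is therefore given by $K$-linear maps
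\begin{align}\label{equ:diff}
\m^*\otimes_KV^j\longrightarrow V^{j+1}.
\end{align}
The complex is acyclic precisely when all these maps are bijective. Conversely, any sequence of vector spaces $V^j$ with isomorphisms (\ref{equ:diff}) defines a minimal acyclic complex, where $X^j$ is the injective envelope of $V^j$. For such a complex, (\ref{equ:rep}) reads
\begin{align}\label{equ:soc}
\Hom_\T(S(K),\Sigma^jX)\simeq V^j.
\end{align}

\begin{lem}\label{lem:phantom}
Let $X$ and $Y$ be minimal acyclic complexes of injective modules.
\begin{enumerate}
\item A cochain map $f\colon X\rightarrow Y$ is phantom if and only if it vanishes on the socles. In this case, its image lies in the socles. In particular, $\Ph^2=0$.
\item There is a homomorphism $\rho_X\colon R^\dagger\rightarrow \End_\T(X)$ of $k$-algebras such that $\rho_X(\gamma)$ acts on the socles by the residue class of $\gamma$, and commutes with all phantom endomorphisms of $X$. For $m\in \m$, the morphism $\rho_X(m)$ is the multiplication by $m$.
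\end{enumerate}
\end{lem}

\begin{proof}
The first assertion of (1) follows from (\ref{equ:soc}) and Proposition~\ref{prop:sing}(2). If $f$ vanishes on the socles, then by the naturality in Lemma~\ref{lem:inj}(1) it induces zero on the quotients by the socles. So its image lies in the socles.

For (2), write each $X^j$ as a direct sum of copies of $E$, and let $\gamma\in R^\dagger$ act diagonally. By Lemma~\ref{lem:inj}(1), it acts by its residue class both on $V^j$ and on $X^j/V^j$. Hence it commutes with any $R$-linear map $X^j\rightarrow X^l$ that vanishes on $V^j$ and has image in $V^l$. This applies to the differential and, by (1), to phantom cochain maps.
\end{proof}

\begin{prop}\label{prop:center}
There is an isomorphism $K\simeq Z(\overline{\T})$ which sends the residue class of $\gamma\in R^\dagger$ to the family of the classes of the morphisms $\rho_X(\gamma)$.
\end{prop}

\begin{proof}
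By Lemma~\ref{lem:phantom}(1), a morphism in $\overline{\T}$ between minimal complexes is determined by its action on the socles. Thus the class of $\rho_X(\gamma)$ depends only on the residue class $\lambda$ of $\gamma$, and is natural in $X$. We obtain homomorphisms
$$K\longrightarrow Z(\overline{\T})\longrightarrow Z(\T^c)=K,$$
where the equality is Proposition~\ref{prop:sing}(2). Under (\ref{equ:soc}), the multiplication by $\lambda$ on $V^0$ corresponds to precomposition with $S(\lambda)$, since (\ref{equ:rep}) is natural in $M$. So the composite above is the identity. The second map is injective by Lemma~\ref{lem:center}(1), and therefore both maps are bijective.
\end{proof}

The radical $\m$ acts on every object of $\T$ by phantom morphisms, and in particular acts as zero on compact objects. The following result is the key observation.

\begin{prop}\label{prop:words}
Assume that $n\geq 2$. Then there is a minimal acyclic complex $X$ of injective modules such that $\rho_X$ is injective.
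\end{prop}

\begin{proof}
Choose a basis of $\m^*$, and call its elements \emph{letters}. Let $V$ be the $K$-vector space having as a basis all infinite words $w=a_1a_2a_3\cdots$ in these letters. Prefixing a letter defines an isomorphism
$$\m^*\otimes_KV\stackrel{\sim}\longrightarrow V,\quad a\otimes w\mapsto aw.$$
Let $X$ be the minimal acyclic complex with $V^j=V$ for all $j\in \Z$ and with this isomorphism as (\ref{equ:diff}). Since $X\neq 0$, the kernel of $\rho_X$ is contained in $\m$.

Suppose that the multiplication by $m\in \m$ on $X$ equals $dh+hd$ for a homotopy $h$. Each $h^j\colon X^j\rightarrow X^{j-1}$ restricts to a linear endomorphism of $V$, still denoted by $h^j$. It induces $1\otimes h^j$ on the quotients by the socles. We evaluate the homotopy relation on an element of $X^j$ whose class is $a\otimes w$, and obtain
$$a(m)\,w=a\,h^j(w)+h^{j+1}(aw)$$
for all letters $a$, all words $w$ and all $j\in\Z$.

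For $w=a_1a_2a_3\cdots$, let $w_i$ be the word obtained by deleting its $i$-th letter. Applying the above identity $r$ times, we get
\begin{align}\label{equ:words}
h^0(w)=\sum_{i=1}^r(-1)^{i-1}a_i(m)\,w_i+(-1)^r a_1\cdots a_r\,h^{-r}(a_{r+1}a_{r+2}\cdots).
\end{align}
Now let $w$ be the periodic word that runs cyclically through all the $n$ letters. As $n\geq 2$, we have $a_i\neq a_{i+1}$ for every $i$. So the first position at which $w_i$ differs from $w$ is $i$. In particular, the words $w_1,\dots,w_r$ are distinct, and none of them begins with $a_1\cdots a_r$. By (\ref{equ:words}), the coefficient of $w_i$ in $h^0(w)$ is $(-1)^{i-1}a_i(m)$ for every $i\geq 1$.

But $h^0(w)$ is a finite linear combination of words. Therefore $a_i(m)=0$ for all large $i$. Every letter occurs infinitely often in $w$, and we conclude that $m=0$.
\end{proof}

\section{Recovering the ring}

In this section, we prove the main result on singularity categories and give examples.

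\begin{thm}\label{thm:main}
Let $R$ and $R'$ be $k$-algebras of type $(K,n)$ with $n\geq 2$. Then $\Kac{R}$ and $\Kac{R'}$ are compact-completions of the same triangulated category. Moreover, the following statements are equivalent.
\begin{enumerate}
\item The $k$-algebras $R$ and $R'$ are isomorphic.
\item The categories $\Kac{R}$ and $\Kac{R'}$ are triangle equivalent.
\item The categories $\Kac{R}$ and $\Kac{R'}$ are equivalent as $k$-linear categories.
\end{enumerate}
\end{thm}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:Krause} and Proposition~\ref{prop:sing}(1). The implications ``(1)$\Rightarrow$(2)$\Rightarrow$(3)'' are clear.

Write $\T=\Kac{R}$ and $\T'=\Kac{R'}$, and let $\Phi\colon \T\rightarrow \T'$ be a $k$-linear equivalence. By Lemma~\ref{lem:center}(2) and Proposition~\ref{prop:center}, it induces an isomorphism between the centers of $\overline{\T}$ and $\overline{\T'}$, that is, a $k$-algebra automorphism $\theta$ of $K$.

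For a nonzero object $X$ of $\T$, let $\Gamma_X\subseteq \End_\T(X)$ be the subalgebra of those endomorphisms whose class in $\overline{\T}$ is given by an element of $Z(\overline{\T})=K$. There is an exact sequence
$$0\longrightarrow \Ph(X,X)\longrightarrow \Gamma_X\longrightarrow K\longrightarrow 0.$$
We use the same notation in $\T'$. Then $\Phi$ induces an isomorphism $\Gamma_X\simeq\Gamma_{\Phi X}$ lying over $\theta$. If $X$ is minimal, Lemma~\ref{lem:phantom} shows that $\rho_X$ maps $R^\dagger$ to $\Gamma_X$ and lies over the identity of $K$. It also shows that $\Ph(X,X)$ has square zero, and that the left and right actions of $K$ on it agree. Hence every $K$-subspace of $\Ph(X,X)$ is an ideal of $\Gamma_X$.

Take $X$ as in Proposition~\ref{prop:words}, and choose a $K$-linear complement $N$ of $\rho_X(\m)$ in $\Ph(X,X)$. Then $\rho_X$ induces an isomorphism $R^\dagger\simeq \Gamma_X/N$. Replacing $\Phi X$ by an isomorphic minimal complex, we obtain a homomorphism
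$$(R')^\dagger\xrightarrow{\;\rho_{\Phi X}\;} \Gamma_{\Phi X}\simeq \Gamma_X\longrightarrow \Gamma_X/N\simeq R^\dagger$$
lying over $\theta^{-1}$. The same argument, applied to a quasi-inverse of $\Phi$, gives a homomorphism $R^\dagger\rightarrow (R')^\dagger$ lying over $\theta$. By Lemma~\ref{lem:inj}(2) and Lemma~\ref{lem:Fitting} below, we have $R^\dagger\simeq (R')^\dagger$. Then (1) follows from Lemma~\ref{lem:inj}(3).
\end{proof}

\begin{lem}\label{lem:Fitting}
Let $\Gamma$ and $\Gamma'$ be $k$-algebras of type $(K,n)$. Assume that there are homomorphisms $f\colon \Gamma\rightarrow \Gamma'$ and $g\colon \Gamma'\rightarrow \Gamma$ which induce mutually inverse maps on the residue fields. Then $\Gamma\simeq\Gamma'$.
\end{lem}

\begin{proof}
We identify the residue fields by means of $f$. Then $f$ and $g$ are $K$-linear on the radicals $\m$ and $\m'$. By Fitting's lemma, we have $\m=\m_0\oplus \m_1$, where $gf$ is bijective on $\m_0$ and nilpotent on $\m_1$. The subalgebra $\Gamma_0=(gf)^n(\Gamma)$ maps onto $K$ with kernel $\m_0$. Therefore $gf$ restricts to an automorphism of $\Gamma_0$, and $\Gamma$ is the trivial extension $\Gamma_0\ltimes \m_1$. Similarly, $\Gamma'=\Gamma'_0\ltimes \m'_1$, where $fg$ restricts to an automorphism of $\Gamma_0'=(fg)^n(\Gamma')$.

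Since $f(\Gamma_0)\subseteq \Gamma_0'$ and $g(\Gamma'_0)\subseteq \Gamma_0$, the map $f$ restricts to an isomorphism $\Gamma_0\simeq \Gamma_0'$. It follows that $\m_1$ and $\m_1'$ have the same dimension over $K$. Both algebras act on these spaces through $K$, so the two trivial extensions are isomorphic.
\end{proof}

\begin{exm}
Let $k=\Z$, and let $p$ be a prime. The commutative rings
$$\F_p[x,y]/(x,y)^2\quad \mbox{and}\quad \Z[y]/(p,y)^2$$
are of type $(\F_p,2)$ and have different characteristics. So they are singularly equivalent, while their homotopy categories of acyclic complexes of injective modules are not equivalent as categories. Concretely, $p$ annihilates the first category. In the second, it annihilates all compact objects, but not the complex of Proposition~\ref{prop:words}.
\end{exm}

\begin{exm}\label{exm:imperfect}
Let $k$ be an imperfect field of characteristic $p$. Choose $a\in k\setminus k^p$, and set $K=k[u]/(u^p-a)$. The commutative $k$-algebras
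$$R=K[x,y]/(x,y)^2\quad \mbox{and}\quad R'=k[u,y]/(u^p-a,y)^2$$
are of type $(K,2)$ and have dimension $3p$. The element $a$ is a $p$-th power in $R$. It is not a $p$-th power in $R'$: a $p$-th root would have the form $u+m$ with $m$ in the radical, and $(u+m)^p=u^p\neq a$. Hence $\Dsg(R)$ and $\Dsg(R')$ are $k$-linearly triangle equivalent, but there is no $k$-linear equivalence between $\Kac{R}$ and $\Kac{R'}$.
\end{exm}

\begin{exm}
Let $K$ be an extension of a field $k$, and let $\partial_1,\dots,\partial_{2r}$ be $k$-derivations of $K$ which are linearly independent over $K$. Define a multiplication on $R_r=K\oplus (Kx\oplus Ky)$ by
$$(\lambda,v)(\mu,w)=\Big(\lambda\mu,\;\lambda w+\mu v+\sum_{i=1}^r\partial_{2i-1}(\lambda)\,\partial_{2i}(\mu)\,x\Big).$$
The sum is a Hochschild cocycle, so $R_r$ is a $k$-algebra of type $(K,2)$. The commutator of $R_r$ induces an alternating $K$-bilinear map on the K\"ahler differentials $\Omega_{K/\Z}$, with values in the radical of $R_r$. The kernel of this bilinear map has codimension $2r$. Thus $r$ is an invariant of the ring $R_r$, and we may apply Theorem~\ref{thm:main} over $\Z$.

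For $k=\F_p(a,b)$ and $K=k(a^{1/p},b^{1/p})$, we obtain two algebras $R_0$ and $R_1$ of dimension $3p^2$. They are $k$-linearly singularly equivalent, and their compact-completions are inequivalent even after forgetting the $k$-linear structures.

For an arbitrary field $k$, take $K=k(s_1,s_2,\dots)$ with its partial derivatives. Then the categories $\Kac{R_r}$, $r\geq 0$, are pairwise inequivalent compact-completions of a single $k$-linear triangulated category.
\end{exm}

\begin{rem}
(1) The hypothesis $n\geq 2$ is needed in Theorem~\ref{thm:main}. If $n=1$, then $R$ is selfinjective and $\Kac{R}$ is the stable category of all $R$-modules, which is the category of $K$-vector spaces. This is the situation of \cite{Sch}.

(2) For finite dimensional algebras, \cite[Proposition~3.1]{CLW} turns a singular equivalence induced by a bimodule into an equivalence of the compact-completions. Example~\ref{exm:imperfect} shows that this conclusion fails for general singular equivalences.

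(3) If $K$ is a finite separable extension of a field $k$, then there is only one $k$-algebra of type $(K,n)$, by the Wedderburn--Malcev theorem. We do not know whether there is a counterexample among finite dimensional algebras over a perfect field.
\end{rem}

\section{Connective dg rings}

In this section, we construct two dg rings concentrated in degrees $-1$ and $0$ whose perfect derived categories are equivalent, but whose derived categories are not. The derived category of such a dg ring has a compact generator without positive self-extensions. In particular, it is approximable in the sense of \cite{Nee18a}.

Fix a prime $p$. Let $U$ and $\tU$ be the rings of eventually constant sequences $u=(u_0,u_1,\dots)$ in $\F_p$ and in $\Z/p^2$, respectively. We write $u_\infty$ for the eventual value of $u$. Consider the $U$-bimodule
$$L=\{(e,u)\in U\times U\;|\; e_\infty=u_\infty\},\qquad a(e,u)b=(ae\,b_\infty,\;aub).$$
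The second projection gives an exact sequence of $U$-bimodules
\begin{align}\label{equ:ext}
0\longrightarrow J\longrightarrow L\longrightarrow U\longrightarrow 0,
\end{align}
where $J$ is identified with the set of finitely supported sequences.

Let $A$ be the dg ring with $A^0=\tU$ and $A^{-1}=L$, where $\tU$ acts on $L$ through $U$. Its differential is the composite $L\rightarrow U\simeq p\tU\subseteq \tU$. The Leibniz rule holds because $p$ annihilates $L$. Define $B$ in the same way from the split extension $J\oplus U$ in place of $L$. The two dg rings have the same subring $\tU\oplus J$ of cocycles, and the same ideal $p\tU$ of coboundaries. There is an evident quasi-isomorphism from $B$ to the trivial extension $U\ltimes \Sigma J$, which has zero differential and is an $\F_p$-algebra.

Let $U_n\subseteq U$ and $\tU_n\subseteq \tU$ be the subrings of those sequences that are constant from the index $n$ on. Let $A_n\subseteq A$ be the dg subring formed by $\tU_n$ and the preimage of $U_n$ in $L$. Define $B_n\subseteq B$ similarly. Each of these subrings contains $J$.

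\begin{lem}\label{lem:local}
There is an isomorphism $A_n\simeq B_n$ of dg rings which is the identity on $\tU_n\oplus J$.
\end{lem}

\begin{proof}
Let $t_n\in U_n$ be the characteristic function of $\{n,n+1,\dots\}$. We have $bt_n=b_\infty t_n$ for $b\in U_n$. It follows that $(e,u)\mapsto (e-ut_n,u)$ is an isomorphism of $U_n$-bimodules from $A_n^{-1}$ to $J\oplus U_n$. It commutes with the differentials and fixes $J$.
\end{proof}

We denote by $\mathbf{D}(A)$ the derived category of dg $A$-modules. Its subcategory $\per(A)$ of compact objects is the thick subcategory generated by $A$; see \cite{Kel}.

\begin{thm}\label{thm:dg}
There is a triangle equivalence $\per(A)\simeq\per(B)$. However, $\mathbf{D}(A)$ and $\mathbf{D}(B)$ are not equivalent as categories.
\end{thm}

\begin{proof}
Let $\Lambda$ be one of $A$, $B$, $A_n$ and $B_n$. Consider the dg $\Lambda$-modules $(P,\delta)$ of the following form. Here $P$ is a finite direct sum of shifts of modules $\Lambda e$, with $e\in \Lambda^0$ idempotent, and the differential of $P$ is modified by adding a degree one endomorphism $\delta$ whose matrix has entries in $J$. Any such $\delta$ is allowed, since $J$ consists of cocycles and has square zero. For degree reasons, $\delta$ is strictly triangular. So $(P,\delta)$ is perfect and homotopically projective. Let $\mathcal{M}(\Lambda)\subseteq \per(\Lambda)$ be the full subcategory of these modules. The categories $\mathcal{M}(A)$ and $\mathcal{M}(B)$ have the same objects, in the sense that they are described by the same data.

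Write a homogeneous map $f\colon (P,\delta)\rightarrow (P',\delta')$ as $f_0+f_1$, where the matrices $f_0$ and $f_1$ have entries in $\Lambda^0$ and $\Lambda^{-1}$, respectively. Its differential is
$$\partial f_1+\big(\delta'f_0-(-1)^{|f|}f_0\delta\big),$$
where $\partial$ applies the differential of $\Lambda$ to each entry, up to sign. The first summand has entries in $\Lambda^0$, and the second has entries in $J$. Hence $f$ is closed if and only if $f_1$ has entries in $J$ and the second summand vanishes. The coboundaries are the sums of an arbitrary map with entries in $p\Lambda^0$ and a map of the same form as the second summand. These descriptions are identical for $A$ and $B$. Moreover, composing closed maps only involves the common subring $\tU\oplus J$. We obtain an isomorphism of categories
$$\Phi\colon \mathcal{M}(A)\longrightarrow \mathcal{M}(B)$$
which commutes with $\Sigma$.

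We claim that $\mathcal{M}(B_n)$ is closed under cones, up to isomorphism. By the quasi-isomorphism $B_n\rightarrow U_n\ltimes \Sigma J$, it suffices to check the corresponding statement over the latter dg ring. Since $U_n$ is semisimple, the component $f_0$ of a closed map $f$ of degree zero is, after a change of decompositions, the direct sum of an identity and a zero map. The corresponding block in the differential of the cone of $f$ is invertible. Gaussian elimination splits off a contractible summand, and the differential of the remaining summand has entries in $J$. This proves the claim. By Lemma~\ref{lem:local}, it also holds for $A_n$.

Any morphism $f$ in $\mathcal{M}(A)$ involves only finitely many elements of $\tU$, so it comes from $\mathcal{M}(A_n)$ for some $n$. There it extends to an exact triangle. We may extend scalars in this triangle along $A_n\subseteq A$, or along $A_n\simeq B_n\subseteq B$. This produces exact triangles in $\mathcal{M}(A)$ and in $\mathcal{M}(B)$. They correspond to each other under $\Phi$, since the isomorphism in Lemma~\ref{lem:local} is the identity on cocycles. Therefore, $\mathcal{M}(A)$ and $\mathcal{M}(B)$ are triangulated, and $\Phi$ is a triangle equivalence. Passing to idempotent completions, we obtain $\per(A)\simeq \per(B)$.

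Since $B$ is quasi-isomorphic to an $\F_p$-algebra, $p$ annihilates every morphism in $\mathbf{D}(B)$. It remains to find an object $X$ in $\mathbf{D}(A)$ with $p\cdot 1_X\neq 0$. Let $I\subseteq \tU$ be the ideal of finitely supported sequences, and set $M=\tU/I=\Z/p^2$. The $\tU$-module $M$ is flat, and has the projective resolution $I\rightarrow \tU$. Set $X=A\otimes_{\tU}M$. The first projection identifies $L/LI$ with $U$. So, as a complex of $\tU$-modules in degrees $-1$ and $0$, the object $X$ is
$$U\longrightarrow \Z/p^2,\quad e\mapsto p\,e_\infty.$$
Under the adjunction $\End_{\mathbf{D}(A)}(X)\simeq \Hom_{\mathbf{D}(\tU)}(M,X)$, the morphism $p\cdot 1_X$ corresponds to the cochain map from $I\rightarrow \tU$ to $X$ which is $u\mapsto pu_\infty$ in degree $0$ and zero in degree $-1$. A null-homotopy for it is a $\tU$-linear map $h\colon \tU\rightarrow U$ satisfying $h(1)_\infty=1$ and $h(I)=0$. The second condition says that $I\cdot h(1)=0$, that is, $h(1)=0$. This contradicts the first condition. Hence $p\cdot 1_X\neq 0$.
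\end{proof}

\section{A triangulated category without compact-completions}

In this final section, we show that a compact-completion need not exist.

Let $\mathcal{F}$ be the category of finitely generated free $\Z/4$-modules. By \cite[Theorem~1]{MSS}, it has a triangulation whose translation functor is the identity and in which
$$\Z/4\stackrel{2}\longrightarrow \Z/4\stackrel{2}\longrightarrow \Z/4\stackrel{2}\longrightarrow \Z/4$$
is an exact triangle. Let $\mathcal{C}$ be the direct limit of the product categories $\mathcal{F}^{n+1}$ along the triangle functors
$$\mathcal{F}^{n+1}\longrightarrow \mathcal{F}^{n+2},\quad (X_0,\dots,X_n)\mapsto (X_0,\dots,X_n,X_n).$$
We declare a triangle in $\mathcal{C}$ to be exact if it is isomorphic to the image of an exact triangle in some $\mathcal{F}^{n+1}$. Each axiom of a triangulated category involves only finitely many objects and morphisms, so $\mathcal{C}$ is triangulated.

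As an additive category, $\mathcal{C}$ is the category of finitely generated projective modules over the ring $\tU$ of eventually constant sequences in $\Z/4$. In particular, it is idempotent-complete and has a countable skeleton.

The obstruction comes from the following lemma, which holds in any triangulated category. It is a variant, involving no model, of the argument in \cite{MSS} that excludes topological models for $\mathcal{F}$.

\begin{lem}\label{lem:exotic}
Let $N$ be an object in a triangulated category. Assume that there are an isomorphism $\sigma\colon N\rightarrow \Sigma N$ and an exact triangle
$$N\stackrel{2}\longrightarrow N\stackrel{2}\longrightarrow N\stackrel{2\sigma}\longrightarrow \Sigma N.$$
Let $\varphi\colon W\rightarrow \Sigma N$ be a morphism such that $\varphi z=0$ for all $z\colon \Sigma N\rightarrow W$. Then $2\varphi=0$.
\end{lem}

\begin{proof}
Choose exact triangles
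$$N\stackrel{i}\longrightarrow G\stackrel{q}\longrightarrow W\stackrel{\varphi}\longrightarrow \Sigma N\quad \mbox{and}\quad N\stackrel{i'}\longrightarrow H\stackrel{q'}\longrightarrow W\stackrel{2\varphi}\longrightarrow \Sigma N.$$
We apply the octahedral axiom to the composite of $-\Sigma^{-1}\varphi\colon \Sigma^{-1}W\rightarrow N$ with $2\colon N\rightarrow N$, using the given triangle for the latter morphism. It provides morphisms $\alpha\colon G\rightarrow H$ and $\gamma\colon H\rightarrow N$ satisfying
\begin{align}\label{equ:oct}
\alpha i=2i',\qquad q'\alpha=q,\qquad \gamma\alpha=0,\qquad 2\sigma\gamma=-\varphi q'.
\end{align}
The pair $(1_N,2\cdot 1_W)$ extends to a morphism from the second triangle to the first one. So there is a morphism $\beta\colon H\rightarrow G$ with $\beta i'=i$ and $q\beta=2q'$.

We have $(\alpha\beta-2)i'=0$. Hence there is a morphism $\eta\colon W\rightarrow H$ with
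$$\alpha\beta-2=\eta q'.$$
Since $q'\eta q'=q\beta-2q'=0$, we have $q'\eta=z\circ 2\varphi$ for some $z\colon \Sigma N\rightarrow W$. The hypothesis on $\varphi$ gives $\varphi q'\eta=0$. By the last identity in (\ref{equ:oct}), we infer that $2\gamma\eta=0$.

The given triangle shows that $4\cdot 1_N=0$, and so $4\varphi=0$. Therefore, there is a morphism $\psi\colon W\rightarrow H$ with $q'\psi=2\cdot 1_W$. Using $\gamma\alpha=0$, we compute
$$-2\gamma\psi=\gamma(\alpha\beta-2)\psi=\gamma\eta q'\psi=2\gamma\eta=0.$$
It follows that $2\varphi=\varphi q'\psi=-2\sigma\gamma\psi=0$.
\end{proof}

\begin{thm}\label{thm:none}
The triangulated category $\mathcal{C}$ has no compact-completion. More generally, there is no fully faithful triangle functor from $\mathcal{C}$ to a triangulated category $\T$ with coproducts whose image consists of compact objects.
\end{thm}

\begin{proof}
Suppose that such a functor exists, and regard $\mathcal{C}$ as a subcategory of $\T$. Let $G$ be the constant sequence $(\Z/4,\Z/4,\dots)$, so that $\End(G)=\tU$. Let $G_n$ be its direct summand supported at the index $n$. Set $N=\bigoplus_{n\geq 0}G_n$. Let $i\colon N\rightarrow G$ be the morphism whose components are the inclusions, and form an exact triangle
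$$N\stackrel{i}\longrightarrow G\stackrel{q}\longrightarrow W\stackrel{\varphi}\longrightarrow \Sigma N.$$

Each $G_n$ lies in an exact triangle as in Lemma~\ref{lem:exotic}. A coproduct of exact triangles is exact \cite[Section~1.2]{Nee01}, so the same holds for $N$. Since $G_n$ is compact, the map
$$\Hom(G_n,i)\colon \Hom(G_n,N)=\End(G_n)\longrightarrow \Hom(G_n,G)$$
is bijective. The long exact sequence then gives $\Hom(\Sigma G_n,\varphi)=0$ for each $n$. As $\Sigma N$ is the coproduct of the objects $\Sigma G_n$, we have $\varphi z=0$ for every $z\colon \Sigma N\rightarrow W$. Lemma~\ref{lem:exotic} yields $2\varphi=0$.

Consequently, $2\cdot 1_W=qw$ for some $w\colon W\rightarrow G$. The element $wq\in \End(G)=\tU$ satisfies $wqi=0$. This means that all the terms of the sequence $wq$ vanish, that is, $wq=0$. Then $2q=qwq=0$, and so $2\cdot 1_G$ factors through $i$. Since $G$ is compact, it factors through the inclusion of a finite direct sum of the objects $G_n$. Thus the constant sequence $(2,2,\dots)$ has finite support, which is absurd.
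\end{proof}

\begin{rem}
All three constructions use compact objects that decompose into arbitrarily many direct summands. Finite spectra have no such decompositions, and our results do not decide the conjecture of Margolis.
\end{rem}

\end{document}
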